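\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{MainLem}{Main Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cbA}{\bar{\mathcal A}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\out}{out}

\title{On the dimension of the quotient Aubry set of a smooth Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed connected manifold of dimension $d\geq4$ carries a
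$C^\infty$ Tonelli Lagrangian whose quotient Aubry set is homeomorphic to an
interval. This answers a question of Mather in the negative, in all the
dimensions in which it was open. More precisely, for $d\geq 2$ the largest
topological dimension of the quotient Aubry set of a $C^\infty$ Tonelli
Lagrangian is exactly $\lfloor d/2\rfloor-1$. For each non-zero cohomology
class, this maximum is attained by the kinetic energy of a Riemannian metric.
\end{abstract}

\maketitle

\section{Introduction.}

The Aubry set of a Tonelli Lagrangian splits into static classes, and these
classes form a compact metric space, the \emph{quotient Aubry set}. Smallness
of this space gives the upper semicontinuity of the Aubry set \cite{Bernard},
and it is a hypothesis in other parts of weak KAM theory (see \cite{TranYu} for
a recent instance). Mather \cite{Mather04} asked the following question, which
is called \emph{Mather's problem} in \cite{FFR}: if the Lagrangian is
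$C^\infty$, must the quotient Aubry set be totally disconnected?

Let $d$ be the dimension of the configuration space. Mather \cite{Mather03}
obtained a positive answer for $d\leq2$, and for kinetic energies when $d=3$.
Sorrentino \cite{Sorrentino} obtained one in every dimension for mechanical and
symmetrical Lagrangians with $L(x,0)\in C^{2d-2}$, at the zero cohomology class.
More generally, his theorem covers one distinguished class for each Lagrangian
such that $\frac{\partial L}{\partial v}(x,0)$ is a closed form. The strongest
general results are due to Fathi, Figalli and Rifford \cite{FFR}. For a smooth
Lagrangian they showed that the quotient has zero length if $d\leq3$, and that,
for any $d$, the classes containing a fixed point or a periodic orbit form a set
of Hausdorff dimension zero. The quotient is also known to be finite for generic
Lagrangians \cite{BC}, and to be a point for kinetic energies of non-negative
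Ricci curvature on orientable manifolds \cite{ChengWei}. In the other direction,
there are the counterexamples of Burago, Ivanov and Kleiner \cite{BIK} and of
Mather \cite{Mather04}. These have finite smoothness, and their dimension grows
with the number of derivatives. To our knowledge, the $C^\infty$ problem has
remained open for every $d\geq4$.

The purpose of this article is to settle it. We prove that, if $d\geq 2k+2$,
every non-empty compact subset of the torus $\T^k$ is homeomorphic to the
quotient Aubry set of a $C^\infty$ Tonelli Lagrangian, on any given closed
connected $d$-manifold. So the answer to Mather's question is negative as soon
as $d\geq4$. Combined with an upper bound that follows from the arguments of
\cite{FFR}, this determines the largest possible topological dimension of the
quotient for every $d$. The relation between the dimension of the quotient and
$d$ was proposed as a problem in \cite{Sorrentino}. For a non-zero cohomology
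class our Lagrangian can be a kinetic energy. Hence, for $d\geq 4$, the zero
class is the only one for which Sorrentino's theorem on mechanical Lagrangians
holds.

Mather's examples are of the type of Whitney's function \cite{Whitney}, which is
not constant on an arc of critical points, and their smoothness is limited by a
Morse--Sard phenomenon. We get around this obstruction by means of aperiodic
dynamics. Our Aubry set is the suspension of a compact invariant set of an
infinitely renormalizable diffeomorphism. Most of the gaps of this set are far
too narrow to be seen by a smooth potential, but the dynamics brings each of
them, in turn, to a position where it is wide enough.

Several ingredients come from elsewhere. The passage from a vector field to a
Lagrangian is Ma\~n\'e's \cite{Mane}. The use of smooth maps that compute on the
digits of a point goes back to Moore \cite{Moore}, and the reversible erasure of
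auxiliary data to Bennett \cite{Bennett}. Compositions of H\'enon-like maps were
realized as rescaled iterates of a single map by Turaev \cite{Turaev}. We borrow
these ideas, but use no result from these four papers.

\section{The quotient Aubry set and its dimension.}

Throughout, $M$ is a closed connected smooth manifold of dimension $d$. A
\emph{Tonelli Lagrangian} is a function $L:{\rm T}M\to\R$ that is superlinear in
the fibers and has positive definite fiberwise Hessian. All our Lagrangians are
autonomous, and \emph{smooth} means $C^\infty$.

Let $\eta$ be a smooth closed $1$-form of class $c\in H^1(M;\R)$. Set
$$h_{\eta,t}(x,y)=\inf\int_0^t\big(L(\gamma,\dot\gamma)-\eta(\dot\gamma)\big)\,ds,$$
where $\gamma$ ranges over the piecewise $C^1$ curves from $x$ to $y$. There is
a unique number $\alpha(c)$ such that the functions $h_{\eta,t}+\alpha(c)t$,
$t\geq1$, are uniformly bounded, and these functions are equi-Lipschitz. The
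\emph{Peierls barrier} and \emph{Mather's pseudometric} are
$$h_\eta(x,y)=\liminf_{t\to+\infty}\big(h_{\eta,t}(x,y)+\alpha(c)t\big),
\qquad \delta_c(x,y)=h_\eta(x,y)+h_\eta(y,x).$$
Both are Lipschitz and satisfy the triangle inequality. These facts can be found
in \cite{Mather93,Fathi}.

\begin{Def}
The \emph{Aubry set} is the compact set $\cA_{L,c}=\{x:\delta_c(x,x)=0\}$. The
\emph{quotient Aubry set} $\cbA_{L,c}$ is the metric space associated with the
pseudometric space $(\cA_{L,c},\delta_c)$. Its points are the \emph{static
classes}.
\end{Def}

We first record an upper bound. Its proof is the one given for $d=3$ in
\cite{FFR}, read in arbitrary dimension.

\begin{Prop}\label{upper}
Let $d\geq2$ and let $L$ be a smooth Tonelli Lagrangian. For every $c$, the
space $\cbA_{L,c}$ has zero Hausdorff measure in dimension $(d-1)/2$, and its
topological dimension is at most $\lfloor d/2\rfloor-1$.
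\end{Prop}

\begin{proof}
By Mather's theorems (\cite{Mather93}; see \cite[\S2.1]{FFR}), $\cA_{L,c}$ is
the projection of a Lipschitz graph invariant under the Euler--Lagrange flow,
each orbit of this graph projects into one static class, and
$\delta_c(x,y)\leq C\dist(x,y)^2$ on $\cA_{L,c}$. By \cite[Theorem 1.2]{FFR},
the points of zero velocity give a subset of $\cbA_{L,c}$ of Hausdorff dimension
zero. There is a countable family of embedded $(d-1)$-discs that meets the
projections of all the other orbits.

Ferry's lemma \cite[Appendix A]{FFR} states that if a map $\psi$ from a subset
of $\R^m$ to a metric space satisfies $\dist(\psi(x),\psi(y))\leq C|x-y|^s$ with
$s>1$, then its image has zero Hausdorff measure in dimension $m/s$. Applying it
on each disc, with $m=d-1$ and $s=2$, we get the first assertion. The second
follows because $(d-1)/2\leq\lfloor d/2\rfloor$, and a compact metric space with
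zero Hausdorff measure in the integer dimension $m+1$ has topological dimension
at most $m$ \cite[Chapter VII]{HW}.
\end{proof}

\section{The main result.}

We write $|\cdot|$ for the maximum norm of $\R^n$, and also for the distance
that it induces on $\T^k=\R^k/\Z^k$.

\begin{MainThm}
Let $k\geq1$, let $M$ be a closed connected manifold of dimension $d\geq2k+2$,
and let $X\subset\T^k$ be non-empty and compact.
\begin{itemize}
\item[i)] There is a smooth Tonelli Lagrangian on $M$, of the form
$L(x,v)=\frac12\|v-Z(x)\|_x^2+U(x)$, such that $\cbA_{L,0}$ is homeomorphic
to $X$.
\item[ii)] For every non-zero $c\in H^1(M;\R)$ there is a smooth Riemannian
metric on $M$, with kinetic energy $L$, such that $\cbA_{L,c}$ is homeomorphic
to $X$.
\end{itemize}
In both cases the homeomorphism from the quotient Aubry set onto $X$ can be
chosen Lipschitz.
\end{MainThm}

Taking for $X$ an arc of $\T^1$, and using \cite[Theorem 1.1]{FFR} when
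$d\leq3$, we obtain:

\begin{Cor}[Mather's problem]
The quotient Aubry sets of all smooth Tonelli Lagrangians on $M$ are totally
disconnected if and only if $d\leq3$. If $d\geq4$, one of them is homeomorphic
to $[0,1]$.
\end{Cor}

Taking $X=\T^k$ with $k=\lfloor d/2\rfloor-1$ when $d\geq4$, and using
Proposition \ref{upper}:

\begin{Cor}[Maximal dimension]
If $d\geq2$, the maximum of the topological dimension of $\cbA_{L,c}$, over
smooth Tonelli Lagrangians $L$ on $M$ and classes $c$, equals
$\lfloor d/2\rfloor-1$. For each $c\neq0$ it is attained by a kinetic energy.
\end{Cor}

Since a compact metrizable space of dimension $m$ embeds in $\T^{2m+1}$
\cite[Chapter V]{HW}, we also get:

\begin{Cor}[Realization]
A non-empty compact metrizable space is homeomorphic to a quotient Aubry set of
a smooth Tonelli Lagrangian, on some closed manifold, if and only if it is
finite-dimensional.
\end{Cor}

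\begin{Rem}
Proposition \ref{upper} shows that the condition $d\geq2k+2$ is optimal for
every $k$. Our construction uses flat functions, and it says nothing about
real-analytic Lagrangians.
\end{Rem}

The theorem rests on a statement about diffeomorphisms. Call a function
$\omega:[0,\infty)\to[0,\infty)$ \emph{flat} if it is non-decreasing and, for
every $r\geq0$, there is $C_r$ with $\omega(s)\leq C_rs^r$ for all $s$.

\begin{MainLem}
Let $k\geq1$ and $n\geq2k+1$. There exist a smooth orientation-preserving
diffeomorphism $f$ of $\R^n$, compact sets $\Gamma\subset K$ with
$f(K)\subset K$, a continuous surjection $u:\Gamma\to\T^k$, a flat function
$\omega$ and a constant $A$, such that for all $p,q\in\Gamma$:
\begin{itemize}
\item[i)] $\liminf_{t\to+\infty}|f^t(p)-p|=0$;
\item[ii)] if $u(p)=u(q)$, then $\liminf_{t\to+\infty}|f^t(p)-f^t(q)|=0$;
\item[iii)] if $(x^t)_{t\in\Z}$ is an $m$-periodic sequence in $\R^n$ that
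contains $p$ and $q$, then
$$|u(p)-u(q)|\leq A\sum_{t=0}^{m-1}
\Big(|x^{t+1}-f(x^t)|^2+\omega\big(\dist(x^t,K)\big)\Big).$$
\end{itemize}
\end{MainLem}

It is proved in Section \ref{secmain}. We also need an elementary fact.

\begin{Lem}\label{majorant}
Let $S$ be a non-empty compact subset of a closed connected Riemannian manifold
$M$, and let $\omega$ be flat. There is a smooth function
$U\geq\omega(\dist(\cdot,S))$ whose zero set is $S$.
\end{Lem}

\begin{proof}
Let $r_m=2^{-m}\operatorname{diam}M$. Mollification gives smooth functions
$\varphi_m:M\to[0,1]$ that vanish on $S$, equal $1$ where
$\dist(\cdot,S)\geq r_m$, and satisfy $\|\varphi_m\|_{C^r}=O(2^{mr})$ for each
$r$. Take $U=\sum_{m\geq1}\big(\omega(2r_m)+2^{-m^2}\big)\varphi_m$.
\end{proof}

\begin{proof}[Proof (Main Theorem)]
Apply the Main Lemma with $n=d-1$. Let $\Gamma_X=u^{-1}(X)$, and let
$K_X\subset K$ be the closure of the union of the forward orbits of the points
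of $\Gamma_X$. These points are recurrent, so $f(K_X)=K_X$. Below, $C$ denotes
constants that depend only on the construction.

\medskip\noindent\emph{Step 1: the Lagrangian.}
Consider the mapping torus
$$W=(\R\times\R^n)\big/\big((\theta+1,x)\sim(\theta,f(x))\big),$$
with its vector field $\partial_\theta$ and its closed form $d\theta$. We
identify $x\in\R^n$ with $[0,x]\in W$. The image $S$ of $\R\times K_X$ is
compact and invariant under $\partial_\theta$. Fix open sets
$S\subset W_1\Subset W_2\Subset W$. As $f$ preserves orientation, it is isotopic
to the identity, so $W$ is diffeomorphic to $\T^1\times\R^n$. We may therefore
identify $W$ with a tubular neighborhood of any embedded loop in $M$ whose
normal bundle is trivial.

In case i), take any such loop, any metric $g$, and any smooth vector field $Z$
on $M$ equal to $\partial_\theta$ on $W_1$. Put $c=0$ and $\eta=0$.

In case ii), take a loop on which $c$ is positive, run through it twice, and
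perturb it to an embedded loop. Its normal bundle is orientable, hence trivial.
We can thus arrange that $c|_W=a[d\theta]$ with $a>0$, and choose a
representative $\eta$ of $c$ equal to $a\,d\theta$ on $W_2$. Choose a metric for
which, on $W_2$, the field $\partial_\theta$ is orthogonal to $\ker d\theta$ and
has squared norm $a$. Multiply it by a smooth function $\geq1$ that equals $1$
on $W_1$ and is large outside $W_2$. For the resulting metric $g$, the vector
field $Z$ dual to $\eta$ satisfies $\|Z\|^2\leq a$ on $M$, while
$Z=\partial_\theta$ and $\|Z\|^2=a$ on $W_1$.

In both cases, let $\widetilde W$ be the compact set of those
$(\theta,x)\in[-3,3]\times\R^n$ that project into $\overline{W_1}$. The function
$(\theta,x)\mapsto\dist(x,K_X)$ is Lipschitz and vanishes on the whole preimage
of $S$. Hence there is $C_1$ such that
\begin{equation}\label{distances}
\dist(x,K)\leq\dist(x,K_X)\leq C_1\dist_g([\theta,x],S)
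\qquad\text{on }\widetilde W.
\end{equation}
By Lemma \ref{majorant}, there is a smooth $U:M\to[0,1]$ with
\begin{equation}\label{potential}
U^{-1}(0)=S,\qquad \omega\big(2C_1\dist_g(\cdot,S)\big)\leq CU .
\end{equation}
In case i), put $\hat L=L=\frac12\|v-Z\|^2+U$. In case ii), let $L$ be the
kinetic energy of the metric $(1+U)g$, and put
$$\hat L=L-\eta+\tfrac a2
=\tfrac12\|v-Z\|^2+\tfrac12\big(a-\|Z\|^2\big)+\tfrac12U\|v\|^2 .$$
Here all norms are those of $g$. In case ii) we have
$aU\leq(a-\|Z\|^2)+2U\|v\|^2+2\|v-Z\|^2\leq4\hat L$. So, in both cases,
\begin{equation}\label{coercive}
\|v-Z\|^2+U\leq C\hat L\quad\text{on }{\rm T}M,\qquad
\hat L(x,Z(x))=0\quad\text{for }x\in S.
\end{equation}
Thus $\hat L$ is non-negative and vanishes along arbitrarily long curves. It
follows that $\hat L=L-\eta+\alpha(c)$ and that $h_\eta\geq0$. From now on,
\emph{action} means the integral of $\hat L$.

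\medskip\noindent\emph{Step 2: the Aubry set.}
For each $r>0$, the action of the curves $\gamma:[0,1]\to M$ with
$\dist_g(\gamma(0),S)\geq2r$ has a positive lower bound. To see this, fix
$\tau\in(0,1]$ with $\tau\max\|Z\|\leq r/2$. Either $\gamma$ stays at distance
at least $r$ from $S$ during $[0,\tau]$, or
$\int_0^\tau\|\dot\gamma-Z\|\,dt\geq r/2$. In both cases \eqref{coercive} gives
the bound. In particular $\cA_{L,c}\subset S$.

If $x\in S$ and $y$ is a limit point of the $Z$-orbit of $x$ as $t\to+\infty$,
then $h_\eta(x,y)=0$, because the orbit has zero action and the $h_{\eta,t}$ are
equi-Lipschitz. By part i) of the Main Lemma, the forward orbit of each
$p\in\Gamma_X$ therefore lies in $\cA_{L,c}$, and in a single static class.
These orbits are dense in $S$, so $\cA_{L,c}=S$. The image of $\Gamma_X$ in
$\cbA_{L,c}$ is compact and dense, so it is all of $\cbA_{L,c}$. Finally, if
$p,q\in\Gamma_X$ and $u(p)=u(q)$, then
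$$\delta_c(p,q)=\delta_c(f^t(p),f^t(q))\leq C|f^t(p)-f^t(q)|$$
for all integers $t\geq0$, and part ii) gives $\delta_c(p,q)=0$.

It now suffices to prove that
\begin{equation}\label{lip}
|u(p)-u(q)|\leq C\,\delta_c(p,q)\qquad\text{for }p,q\in\Gamma_X .
\end{equation}
Indeed, $u$ then induces a Lipschitz bijection from the compact space
$\cbA_{L,c}$ onto $X$, and such a map is a homeomorphism.

\medskip\noindent\emph{Step 3: proof of \eqref{lip}.}
We may assume that $\delta_c(p,q)<\cI_0$, where $\cI_0>0$ is a small constant.
Join $p$ to $q$, and $q$ to $p$, by curves of duration at least $2$ whose total
action $\cI<\cI_0$ is as close as we wish to $\delta_c(p,q)$. Repeating them, we
get a periodic curve $\gamma:\R\to M$. By Step 2, it stays in $W_1$ if $\cI_0$
is small. Let $\theta(t)$ be a real lift of its angular coordinate. By
\eqref{coercive} and the Cauchy--Schwarz inequality, for small $\cI_0$,
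$$|\theta(t)-\theta(s)-(t-s)|\leq C\sqrt{\cI}\leq\tfrac14
\qquad\text{if }|t-s|\leq1 .$$
Hence $|\theta(t)-\theta(s)|\leq\frac34$ if $|t-s|\leq\frac12$, and
$\theta(t)-\theta(s)\geq\frac12(t-s)$ if $t-s\geq\frac12$.

In one period, $\theta$ increases by an integer $m\geq2$. Choose times $t_i$,
$i\in\Z$, with $\theta(t_i)=i$, such that $t_{i+m}-t_i$ is the period and the
endpoints $p$ and $q$ of our two curves occur among the points
$x^i=\gamma(t_i)\in\R^n$. The inequalities above give
$\frac12<t_{i+1}-t_i\leq2$.

Let $\cI_i$ be the action on $[t_i,t_{i+1}]$. On this interval $\gamma$ lifts to
a curve $(\theta(t)-i,x(t))$ in $\widetilde W$, with $x(t_i)=x^i$ and
$f(x(t_{i+1}))=x^{i+1}$. Since $|\dot x|\leq C\|\dot\gamma-Z\|$, we have
$|x(t)-x^i|\leq C\sqrt{\cI_i}$. As $f$ is locally Lipschitz,
$$|x^{i+1}-f(x^i)|^2\leq C\cI_i .$$
Moreover $\omega(s+s')\leq\omega(2s)+\omega(2s')$, so \eqref{distances},
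\eqref{potential} and flatness give
$$\omega(\dist(x^i,K))\leq\omega\big(2C_1\dist_g(\gamma(t),S)\big)
+\omega\big(C\sqrt{\cI_i}\big)\leq CU(\gamma(t))+C\cI_i .$$
Averaging over $t\in[t_i,t_{i+1}]$, we find $\omega(\dist(x^i,K))\leq C\cI_i$.
Part iii) of the Main Lemma now yields $|u(p)-u(q)|\leq C\cI$, and \eqref{lip}
follows.
\end{proof}

\section{Proof of the Main Lemma.}\label{secmain}

It is enough to treat $n=2k+1$. For larger $n$, take the product of $f$ with the
identity, and the products of $\Gamma$ and $K$ with $\{0\}$; projecting a
sequence to $\R^{2k+1}$ does not increase the sum in iii). From now on $n=2k+1$,
points of $\R^n$ are written $x=(x_0,\dots,x_{n-1})$, and
$\one=(1,\dots,1)\in\Z^k$.

We shall use a sequence of maps $f_j$ such that $f_{j+1}$ is a rescaled iterate
of $f_j$ on each of many small boxes. The boxes are labelled by the values of
$k$ counters. The map $f_{j+1}$ sends a signal $\iota$, which $f_j$ adds to its
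counters; the carry is in turn the signal sent by $f_j$.

\begin{Prop}\label{renorm}
There are integers $T,\kappa\geq2$, numbers $\mu,\e\in(0,1)$ and $\Lambda\geq1$,
and a map $\iota:\R^n\to[-1,1]^k$ with the following property. Put
$Q=[-\mu,\mu]^n$ and, for $j\geq1$,
$$D_j=\kappa^kj,\qquad N_j=\kappa D_j^2,\qquad \e_j=\e/D_j,\qquad
E_j=\{0,\dots,N_j-1\}^k.$$
For each $j$ there are a smooth orientation-preserving diffeomorphism $f_j$ of
$\R^n$ and invertible affine $\frac12$-Lipschitz maps $\Psi_{j,e}$, $e\in E_j$,
sending $2Q$ to pairwise disjoint subsets of $Q$, such that {\rm a)--c)} below
hold. Here $\Gamma_j$ is the Cantor set of the points
$$\bigcap_{m\geq j}\Psi_{j,e_j}\circ\dots\circ\Psi_{m,e_m}(Q),\qquad e_i\in E_i,$$
$K_j$ is the closure of $\bigcup_{t\geq0}f_j^t(\Gamma_j)$, and
$$\Sigma_j=\{x_0:x\in K_j\},\qquad \rho_j(x)=\dist(x_0,\Sigma_j).$$
\begin{itemize}
\item[a)] $K_j\subset Q$ and $\iota(K_j)\subset\Z^k$. Moreover $\iota=\one$ on
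$f_j(\Gamma_j)$, and $\iota=-\one$ on $f_j^2(\Gamma_j)$.
\item[b)] If $\xi\in K_{j+1}$, $\xi'=f_{j+1}(\xi)$ and $x=\Psi_{j,e}(\xi)$, then
$f_j^T(x)=\Psi_{j,e'}(\xi')$, where
$$e+\iota(\xi')=e'+N_j\sum_{t=1}^T\iota(f_j^t(x)).$$
\item[c)] Let $J$ be an interval of $\Z$, and let $(x^t)_{t\in J}$ be
\emph{$j$-regular}, meaning that $\rho_j(x^t)\leq\e_j$ and
$|x^{t+1}-f_j(x^t)|\leq\e_j$ whenever these are defined. Then
$\iota(x^t)\in\Z^k$ for all $t\in J$. Call $t$ \emph{interior} if $t\pm T\in J$,
and call it a \emph{return time} if, in addition, $x^t=\Psi_{j,e^t}(\xi^t)$ for
some $e^t\in E_j$ and $\xi^t\in2Q$. The return times are exactly the interior
elements of one residue class modulo $T$. At each of them,
\begin{equation}\label{c1}
\rho_{j+1}(\xi^t)\leq\Lambda\rho_j(x^t).
\end{equation}
If $t$ and $t+T$ are return times, then
\begin{gather}
|\xi^{t+T}-f_{j+1}(\xi^t)|^2\leq\frac{N_j}2\sum_{s=t}^{t+T-1}|x^{s+1}-f_j(x^s)|^2,
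\label{c2}\\
e^t+\iota(\xi^{t+T})=e^{t+T}+N_j\sum_{s=t+1}^{t+T}\iota(x^s).\label{c3}
\end{gather}
\end{itemize}
\end{Prop}

The proof is in Section \ref{secconstr}. Two features matter here. The factor in
\eqref{c2} is only half the modulus $N_j$ of the counters; this gives the
constant $A$. The factor in \eqref{c1} does not depend on $j$, while
$D_j\to\infty$; this makes $\omega$ flat.

Define
$$\omega_j(s)=\sum_{i\geq j:\ \Lambda^{i-j}s>\e_i}(D_j\cdots D_{i-1})^{-2},$$
where the empty product is $1$. This function is flat, because
$$\omega_j(s)\leq s^r\sum_{i\geq j}(D_j\cdots D_{i-1})^{-2}(\Lambda^{i-j}/\e_i)^r$$
and the products grow factorially. It also satisfies
\begin{equation}\label{omega}
\omega_j(s)\geq1\ \text{ if }s>\e_j,\qquad
\omega_{j+1}(\Lambda s)\leq D_j^2\,\omega_j(s)\leq\tfrac12N_j\,\omega_j(s).
\end{equation}

\begin{Def}
The \emph{$j$-energy} of a sequence $(x^t)_{t\in J}$ at time $t$ is
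$$|x^{t+1}-f_j(x^t)|^2+\omega_j(\rho_j(x^t)),$$
the first term being omitted if $t+1\notin J$. The $j$-energy of a finite
sequence is the sum over all times; that of a periodic sequence is the sum over
one period. The \emph{derived sequence} of a $j$-regular sequence consists of
the points $\xi^t$, at the successive return times.
\end{Def}

By \eqref{omega}, a sequence whose $j$-energy is less than $\e_j^2$ at every
time is $j$-regular. By \eqref{c1}, \eqref{c2} and \eqref{omega}, if a finite or
periodic $j$-regular sequence has $j$-energy $\cE$, then the $(j+1)$-energy
$\cE'$ of its derived sequence satisfies
\begin{equation}\label{energy}
\cE'\leq\tfrac12N_j\cE .
\end{equation}

\begin{Lem}\label{flux}
Let $B=8T+2$ and $A_j=(B+1)\sum_{i\geq j}2^{j-i}\e_i^{-2}$. Every finite sequence
$(x^t)_{t\in J}$ in $\R^n$, with $j$-energy $\cE$, satisfies
$$\Big|\sum_{t\in J}\iota(x^t)\Big|\leq B+A_j\cE .$$
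\end{Lem}

\begin{proof}
The numbers $A_j$ are finite, since $\e_i^{-2}$ is proportional to $i^2$. We
argue by induction on the number of terms, for all $j$ at once. The empty
sequence is trivial.

Remove the times at which the energy is at least $\e_j^2$. There are
$\nu\leq\cE\e_j^{-2}$ of them, and what remains consists of at most $\nu+1$
pieces, each $j$-regular. Consider a piece $J'$, with energy $\cE(J')$. We claim
that
\begin{equation}\label{piece}
\Big|\sum_{t\in J'}\iota(x^t)\Big|\leq B+\tfrac12A_{j+1}\cE(J').
\end{equation}
If it has fewer than two return times, it has at most $4T$ terms, and this is
clear. Otherwise let $t_0<\dots<t_r$ be its return times. At most $4T$ elements
of $J'$ lie outside $(t_0,t_r]$. Summing \eqref{c3} gives
$$N_j\sum_{t_0<t\leq t_r}\iota(x^t)=e^{t_0}-e^{t_r}+\sum_{i=1}^r\iota(\xi^{t_i}).$$
By the inductive hypothesis and \eqref{energy}, the last sum has norm at most
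$B+\frac12N_jA_{j+1}\cE(J')$. Since $|e^{t_0}-e^{t_r}|\leq N_j$ and
$4T+1+B/N_j\leq B$, we get \eqref{piece}.

Adding the contributions of the pieces and of the removed times, we obtain the
bound
$$\nu+(\nu+1)B+\tfrac12A_{j+1}\cE
\leq B+\big((B+1)\e_j^{-2}+\tfrac12A_{j+1}\big)\cE=B+A_j\cE.\qedhere$$
\end{proof}

\begin{proof}[Proof (Main Lemma)]
Take $f=f_1$, $\Gamma=\Gamma_1$, $K=K_1$, $\omega=\omega_1$ and $A=2A_1$. A point
$p\in\Gamma$ determines digits $e_j\in E_j$ and points $p_j\in\Gamma_j$, by
$p_1=p$ and $p_j=\Psi_{j,e_j}(p_{j+1})$. Put $w_0=1$,
$w_j=(N_1\cdots N_j)^{-1}$, and
$$u(p)=\sum_{j\geq1}w_je_j \mod\Z^k.$$
This is a continuous surjection onto $\T^k$. We shall use the following
telescoping identity twice. If $F_1\in\Z^k$ and $e_j+F_{j+1}=e_j'+N_jF_j$ for
$1\leq j\leq l$, then
\begin{equation}\label{telescope}
\sum_{j=1}^lw_je_j'\equiv\sum_{j=1}^lw_je_j+w_lF_{l+1}\mod\Z^k .
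\end{equation}

\medskip\noindent\emph{Parts} i) \emph{and} ii).
Let $l\geq1$ and $\tau\in\{1,2\}$. Repeated use of b) shows that
$$f^{\tau T^l}(p)=\Psi_{1,e_1'}\circ\dots\circ\Psi_{l,e_l'}
\big(f_{l+1}^\tau(p_{l+1})\big),$$
and that \eqref{telescope} applies with
$F_j=\sum_{t=1}^{\tau T^{l+1-j}}\iota(f_j^t(p_j))$.

If $\tau=2$, then $F_{l+1}=0$ by a), so $e_j'=e_j$ for $j\leq l$. Hence
$|f^{2T^l}(p)-p|\leq2^{1-l}\mu$, which proves i).

If $\tau=1$, then $F_{l+1}=\one$. Let $s\in[0,1)^k$ represent $u(p)$. By
\eqref{telescope}, for large $l$ the point $\sum_{j\leq l}w_je_j'$ lies in
$s+[0,w_l]^k$. Fix $l_0$. The integer part is right-continuous, so for large $l$
the digits $e_1',\dots,e_{l_0}'$ are determined by $s$ alone. Thus, if
$u(q)=u(p)$, we have $|f^{T^l}(p)-f^{T^l}(q)|\leq2^{1-l_0}\mu$ for large $l$.
This proves ii).

\medskip\noindent\emph{Part} iii).
Call $\mathbf x_1$ the given sequence, and $\cE_1$ its $1$-energy. Since
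$\rho_1\leq\dist(\cdot,K)$, it suffices to show that
$|u(p)-u(q)|\leq2A_1\cE_1$.

As long as the $j$-energy $\cE_j$ of $\mathbf x_j$ is less than $\e_j^2$, let
$\mathbf x_{j+1}$ be its derived sequence. By c), the period of $\mathbf x_j$ is
then a multiple of $T$, and it is divided by $T$ in passing to
$\mathbf x_{j+1}$. So the process stops: there is a first $l\geq0$ with
$\cE_{l+1}\geq\e_{l+1}^2$. By \eqref{energy} and the definition of $A_{l+1}$,
$$w_l\cE_{l+1}\leq2^{-l}\cE_1,\qquad B+1\leq A_{l+1}\cE_{l+1}.$$

Fix an occurrence of $p$ in $\mathbf x_1$ and an occurrence of $q$ less than one
period later. For $j\leq l+1$ they give occurrences of $p_j$ and $q_j$ in
$\mathbf x_j$, which are at return times if $j\leq l$. Let $F_j$ be the sum of
$\iota$ along $\mathbf x_j$, from the first occurrence (excluded) to the second
(included). Lemma \ref{flux} gives $|F_{l+1}|\leq B+A_{l+1}\cE_{l+1}$. If
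$l\geq1$, then $F_1\in\Z^k$, and by \eqref{c3} the identity \eqref{telescope}
holds for the digits $e_j$ of $p$ and $e_j'$ of $q$. The digits beyond the
$l$-th contribute at most $w_l$ to $u(p)-u(q)$. Therefore
$$|u(p)-u(q)|\leq w_l\big(|F_{l+1}|+1\big)\leq2w_lA_{l+1}\cE_{l+1}
\leq2^{1-l}A_{l+1}\cE_1\leq2A_1\cE_1 .$$
If $l=0$, the same chain holds, its first inequality being trivial.
\end{proof}

\begin{Rem}
The stopping argument shows that $K$ contains no periodic orbit, since such an
orbit would have zero energy. Hence our Aubry sets contain no fixed point and no
periodic orbit, in agreement with \cite{FFR}.
\end{Rem}

\section{Construction of the renormalizable maps.}\label{secconstr}

It remains to prove Proposition \ref{renorm}. Let
$P(x_0,\dots,x_{n-1})=(x_1,\dots,x_{n-1},x_0)$. As $n$ is odd,
$P\in SL_n(\Z)$. Our maps have the H\'enon-like form
\begin{equation}\label{henon}
f_j(x)=P\big(x+G_j(x_0)\big),\qquad G_j:\R\to\{0\}\times\R^{n-1}.
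\end{equation}
If $G_j$ is smooth, this is a smooth diffeomorphism with Jacobian $1$.

The boxes $\Psi_{j,e}(Q)$ will form a grid, with $\kappa^k$ rows in the direction
$x_0$ and $D_j$ rows in each of the $2k$ other directions. There are thus
$N_j^k$ boxes, and rescaling one of them magnifies errors by $O(D_j)$ only,
uniformly in $\kappa$. The function $G_{j+1}$ depends on the long side of a box,
and moves points along its short sides. This is why it can be inserted in $G_j$
without loss of smoothness.

We first describe how the labels are stored and modified. For the moment, let
$\kappa\geq2$ be arbitrary, fix $j$, and write $D=D_j$ and $N=N_j$.

\begin{Def}
We have $n$ \emph{registers}, numbered $0,\dots,n-1$. Each holds $n$
\emph{flags} $\phi_1,\dots,\phi_n\in\{-1,0,1\}$. In addition, register $0$ holds
$k$ \emph{digits} in base $\kappa$, regarded as one integer
$b\in[0,\kappa^k)$, and each other register holds one digit $b\in[0,D)$. The
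\emph{content} of a register is the integer $3^nb+\sum_r3^{r-1}\phi_r$; it
determines the digits and the flags. A \emph{state} is a vector $z\in\Z^n$ of
contents. The first $k$ flags of register $1$ are the \emph{input}, and the
first $k$ flags of register $0$ are the \emph{output}, denoted $\out(z_0)$. An
\emph{operation} adds to the content of one register an integer that depends
only on the content of another one, called its \emph{source}.
\end{Def}

Every state satisfies $|z_i|\leq R_i-1$, where
$$R_0=3^n\kappa^k,\qquad R_1=\dots=R_{n-1}=3^nD\geq R_0 .$$
Write the $\nu$-th component of $e\in E_j$ as $d_1+\kappa d_2+\kappa Dd_3$, with
$0\leq d_1<\kappa$ and $0\leq d_2,d_3<D$. Store $d_1$ as the $\nu$-th digit of
register $0$, $d_2$ in register $2\nu-1$, and $d_3$ in register $2\nu$. Let
$z(e)$ be the resulting state, with all flags zero. The set of these states is a
product:
\begin{equation}\label{product}
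z(E_j)=Y_0\times\dots\times Y_{n-1},\qquad Y_i=3^n\Z\cap[0,R_i).
\end{equation}

\begin{Lem}\label{adder}
There is a finite list of operations, with a marked moment, that acts as
follows. Start with digits $e\in E_j$, input $a\in\{-1,0,1\}^k$, and all other
flags zero. Then all intermediate vectors are states, and at the end the flags
have their initial values. The final digits $e'$, and the output $a'$ at the
marked moment, satisfy $e+a=e'+Na'$. The length of the list, the sources and the
marked moment depend only on $k$.
\end{Lem}

\begin{proof}
Fix a component $\nu$, with digits $d_1,d_2,d_3$ in the bases
$(m_1,m_2,m_3)=(\kappa,D,D)$. Put $c_0=a_\nu$ and, for $r=1,2,3$,
$$c_r=\Big\lfloor\frac{d_r+c_{r-1}}{m_r}\Big\rfloor\in\{-1,0,1\},\qquad
d_r'=d_r+c_{r-1}-m_rc_r .$$
Then $e_\nu+a_\nu=e_\nu'+Nc_3$, and also
\begin{equation}\label{erase}
c_r=-\Big\lfloor\frac{d_r'-c_{r-1}}{m_r}\Big\rfloor .
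\end{equation}
Reserve a flag for $c_{r-1}$ in the register of $d_r$, and use the $\nu$-th
output flag for $c_3$. Thus $c_r$ and $d_r$ are in different registers. Keep
also one spare flag in each register. Over all $\nu$, this uses $2k+1$ flags of
register $0$ and at most $k+2\leq n$ flags of any other, counting the input.

Perform the following stages, each for all $\nu$.
\begin{enumerate}
\item Copy $a_\nu$ into the flag of $c_0$. Then write $c_1,c_2,c_3$ in turn,
using the register of $d_r$ as the source for $c_r$. Mark the end of this stage.
\item For each $r$, copy $c_{r-1}$ into the spare flag of the register of $c_r$.
With that register as source, change $d_r$ into $d_r'$. Then clear the spare
flag by subtracting $c_{r-1}$.
\item Clear $c_3,c_2,c_1$ in this order, using \eqref{erase}. Clear $c_0$ by
subtracting $a_\nu$.
\end{enumerate}
Each of these instructions is an operation.
\end{proof}

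We let these operations add $0$ on source contents that never occur in the
lemma. An increment of register $i$ is then at most $2R_i$ in absolute value.

\medskip\noindent\textbf{The cycle of shears.}
Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and
supported in $(-\frac12,\frac12)$. Let $\mathbf v_0,\dots,\mathbf v_{n-1}$ be
the standard basis. We define \emph{steps} $\sigma_0,\dots,\sigma_{T-1}$ of the
form
$$\sigma_\ell(y)=y+g_\ell(y_i),\qquad
g_\ell(s)=\sum_{m\in\Z,\ |m|<R_i}\chi(s-m)\,h_{\ell,m}(s-m),$$
where $i$ is the source of the step and $h_{\ell,m}:\R\to\R^n$ has zero $i$-th
component. If $z$ is a state and $|\xi|\leq\frac14$, then
\begin{equation}\label{step}
\sigma_\ell(z+\xi)=z+\xi+h_{\ell,z_i}(\xi_i).
\end{equation}
We call $\xi$ the \emph{remainder}. A step with $h=0$ is \emph{idle}. The steps
are the following, in this order; the functions $G_{j+1}$ and
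$\iota:\R\to[-1,1]^k$ that enter them are defined below.
\begin{enumerate}
\item The step $\ell=0$, with source $0$ and $h=G_{j+1}$.
\item Steps with $h(s)=\pm s\,\mathbf v_{i'}$, $i'\neq i$. They act on the
remainder by elementary matrices, and we choose them so that their composition
is $P$.
\item A step $\ell_1$, with source $0$ and
$h(s)=\sum_{\nu=1}^k3^{\nu-1}\iota_\nu(s)\,\mathbf v_1$.
\item The operations of Lemma \ref{adder}, for which each $h_{\ell,m}$ is
constant. At the marked moment we insert an idle step $\ell_2$ with source $0$.
\item A step like (3), with the opposite sign.
\item $n$ idle steps, with sources $0,\dots,n-1$.
\end{enumerate}
We insert further idle steps so that the source of step $\ell$ is
$i=\ell\bmod n$. Then $T$ is a multiple of $n$, $T\geq2n$, and
$3\leq\ell_1<\ell_2$. The numbers $T,\ell_1,\ell_2$ depend only on $k$.

\medskip\noindent\textbf{The constants and the charts.}
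We can now choose, in this order,
\begin{gather*}
\mu=2^{-T-5},\qquad \lambda=\frac{\mu}{100T^2},\qquad
\text{an integer }\kappa\geq\frac{2T\,4^T9^n}{\lambda^2},\\
\Lambda=\frac{R_0}\lambda,\qquad \beta=\frac1{8\Lambda},\qquad
\zeta=\frac{\beta}{2^{T+2}T},\qquad \e=3^{-n}\lambda\zeta .
\end{gather*}
None of these depends on $j$. Neither does the function $\iota$, which we define
by
$$\iota(\lambda s)=\big(\chi(\tfrac s8-1)-\chi(\tfrac s8-2)\big)\one
+\sum_m\chi\big(R_0(s-8\ell_2)-m\big)\out(m),$$
where $m$ runs over the possible contents of register $0$. The bumps have
disjoint supports, so $|\iota|\leq1$. For $x\in\R^n$ we put
$\iota(x)=\iota(x_0)$.

Indices $\ell$ are taken modulo $T$ and represented in $\{0,\dots,T-1\}$; we
write $\ell^-$ for the representative of $\ell-1$. Let
$\Delta=\operatorname{diag}(R_0^{-1},\dots,R_{n-1}^{-1})$, and set
\begin{gather*}
o_\ell=(8\ell,\,30T\ell,\,0,\dots,0,\,8\ell^-),\qquad
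I_\ell=\lambda\,[8\ell-2,8\ell+2],\\
\Theta_\ell(y)=\lambda\big(o_\ell+P^\ell\Delta y\big),\qquad
\Psi_{j,e}(\xi)=\Theta_0(z(e)+\xi).
\end{gather*}
(For $n=3$ the block of zeros in $o_\ell$ is absent.) The $0$-th coordinate of
$\Theta_\ell(y)$ is $\lambda(8\ell+y_i/R_i)$, where $i$ is the source of step
$\ell$. The map $\Theta_\ell^{-1}$ has Lipschitz constant $3^nD_j/\lambda$, so it
turns an error $\e_j$ into an error at most $\zeta$. The maps $\Psi_{j,e}$ are
$\frac12$-Lipschitz and send $2Q$ to disjoint subsets of $Q$.

Call $x$ \emph{admissible of phase $\ell$} (at level $j$) if
$x=\Theta_\ell(z+\xi)$, with $z$ a state and $|\xi|\leq\frac18$. The admissible
points form a closed subset of $Q$. For such a point,
$|x_0-8\lambda\ell|\leq\lambda$, and
\begin{equation}\label{plateau}
\text{$\iota$ is constant on $[x_0-\beta,x_0+\beta]$, with value }
\begin{cases}
\one&\text{if }\ell=1,\\
-\one&\text{if }\ell=2,\\
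\out(z_0)&\text{if }\ell=\ell_2,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\medskip\noindent\textbf{The maps.}
We require that, for every $j$ (with $i=\ell\bmod n$),
\begin{equation}\label{defG}
G_j(\lambda s)=\lambda\sum_{\ell=0}^{T-1}
\Big[\chi(\tfrac s8-\ell)\big(P^{-1}o_{\ell+1}-o_\ell\big)
+P^\ell\Delta\,g_\ell\big(R_i(s-8\ell)\big)\Big].
\end{equation}
All the terms have zero $0$-th component, and the $\ell$-th bracket vanishes
unless $|s-8\ell|<4$. This is a recursive system, since $g_0$ involves
$G_{j+1}$.

\begin{Lem}\label{smooth}
The system \eqref{defG} has a solution $(G_j)_{j\geq1}$ consisting of smooth
functions with values in $\{0\}\times\R^{n-1}$. It satisfies $|G_j|\leq\mu$, and
$|\Delta g_\ell|\leq2$ for all $\ell$.
\end{Lem}

\begin{proof}
On $\{0\}\times\R^{n-1}$, the matrix $\Delta$ is multiplication by
$(3^nD_j)^{-1}$. So the system reads $G_j=G_j^0+\mathcal T_jG_{j+1}$, where
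$G_j^0$ collects the terms other than that of $g_0$, and
$$(\mathcal T_jG)(s)=\frac{\lambda}{3^nD_j}\sum_{|m|<R_0}(\chi G)(\Lambda s-m).$$
Fix $r$. For $\ell\neq0$, the $C^r$ norm of $\Delta h_{\ell,m}$ on
$[-\frac12,\frac12]$ is bounded independently of $j$ and $m$. Moreover
$R_i\leq R_0j$, and $\Lambda$ does not depend on $j$. Hence there is $B_r$,
independent of $j$, such that
$$\|G_j^0\|_{C^r}\leq B_r\,j^r,\qquad
\|\mathcal T_jG\|_{C^r}\leq\frac{B_r}j\|G\|_{C^r}.$$
In the series $G_j=\sum_{m\geq j}\mathcal T_j\cdots\mathcal T_{m-1}G_m^0$, the
term of index $m$ has $C^r$ norm at most $B_r^{m-j+1}m^r/(m-j)!$. So the series
converges in every $C^r$, and it solves the system.

If $|G_{j+1}|\leq\mu$, the list of steps shows that $|\Delta g_\ell|\leq2$ for
all $\ell$, and then \eqref{defG} gives $|G_j|\leq\lambda(30T^2+2)\leq\mu$. By
induction on their number of terms, all partial sums of the series are thus
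bounded by $\mu$, and so are their limits.
\end{proof}

Define $f_j$ by \eqref{henon}. Substituting in \eqref{defG}, we find that
\begin{equation}\label{conj}
f_j(\Theta_\ell(y))=\Theta_{\ell+1}(\sigma_\ell(y))
\qquad\text{whenever }(\Theta_\ell(y))_0\in I_\ell .
\end{equation}
The next lemma follows one cycle, allowing errors.

\begin{Lem}\label{cycle}
Let $e\in E_j$, $\xi\in2Q$ and $\xi'=f_{j+1}(\xi)$. Let $y^0=z(e)+\xi$, and let
$y^1,\dots,y^T$ satisfy
$b:=\sum_{\ell=0}^{T-1}|y^{\ell+1}-\sigma_\ell(y^\ell)|\leq\mu$.
\begin{enumerate}
\item For $\ell\leq\ell_1$, the point $\Theta_\ell(y^\ell)$ is admissible of
phase $\ell$. Moreover $|y^{\ell_1}-z(e)-\xi'|\leq2^Tb$.
\item Suppose also that $\iota$ is constant, with value in $\Z^k$, on
$[\xi_0'-2^Tb,\xi_0'+2^Tb]$. Then $\Theta_\ell(y^\ell)$ is admissible of phase
$\ell$ for all $\ell\leq T$, and there is $e'\in E_j$ such that
$$|y^\ell-z(e')-\xi'|\leq2^Tb\quad\text{for }T-n\leq\ell\leq T,\qquad
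e+\iota(\xi')=e'+N_j\sum_{\ell=1}^T\iota(\Theta_\ell(y^\ell)).$$
\end{enumerate}
\end{Lem}

\begin{proof}
We apply \eqref{step} repeatedly, and count the errors as part of the remainder.
Step $0$ replaces $\xi$ by $\xi+G_{j+1}(\xi_0)$, which has norm at most $3\mu$.
No error has been made before this step, so the Lipschitz constant of $G_{j+1}$
plays no role. Each later step before $\ell_1$ leaves the state unchanged and
acts on the remainder by a matrix of norm at most $2$. The product of these
matrices is $P$, and $P(\xi+G_{j+1}(\xi_0))=\xi'$. So the accumulated error is
at most $2^Tb$, and the remainder stays bounded by $2^T(3\mu+b)\leq\frac18$,
which justifies the use of \eqref{step}. This proves (1).

Under the hypothesis of (2), every subsequent step adds an integer vector. By
induction, the remainder changes only through the errors, and stays within
$2^Tb$ of $\xi'$. Step $\ell_1$ sets the input to $\iota(\xi')$, the operations
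of Lemma \ref{adder} add it to $e$, and the step of type (5) clears the input.
The state is then $z(e')$, with $e+\iota(\xi')=e'+N_ja'$, where $a'$ is the
output at step $\ell_2$. By \eqref{plateau}, the sum of $\iota$ over the cycle
is $\one-\one+a'=a'$.
\end{proof}

\begin{proof}[Proof (Proposition \ref{renorm})]
\emph{Parts} a) \emph{and} b).
We claim that, for all $j$, all $p\in\Gamma_j$ and all $t\geq0$, the point
$f_j^t(p)$ is admissible of phase $t\bmod T$. We use induction on $t$, for all
$j$ at once. Write $p=\Psi_{j,e}(\xi)$ with $\xi\in\Gamma_{j+1}$. For $t\leq1$,
the claim follows from Lemma \ref{cycle}(1) with $b=0$ and from \eqref{conj}.
For $t\geq2$, we have $\tau=\lceil t/T\rceil<t$. So
$\xi,\dots,f_{j+1}^\tau(\xi)$ are admissible at level $j+1$; they lie in $Q$,
and $\iota$ takes values in $\Z^k$ on them. Applying Lemma \ref{cycle}(2) with
$b=0$, together with \eqref{conj}, $\tau$ times in succession proves the claim.

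Hence all points of $K_j$ are admissible, and \eqref{plateau} gives a). Since
$f_{j+1}(K_{j+1})\subset K_{j+1}$, part b) is Lemma \ref{cycle}(2) with $b=0$.
The same lemma gives the following information along the orbits of $\Gamma_j$,
and so, by closure, for every point $\Theta_\ell(y)\in K_j$ of phase $\ell$:
\begin{align}
y_0&\in\Z+\Sigma_{j+1} &&\text{if }\ell\in\{0,\ell_1\},\label{test1}\\
y_i&\in Y_i+[-\mu,\mu] &&\text{if }\ell=T-n+i,\quad 0\leq i<n.\label{test2}
\end{align}
Both conditions concern the source coordinate only. They are therefore
properties of $\Sigma_j\cap I_\ell$.

\medskip\noindent\emph{Part} c).
Let $(x^t)_{t\in J}$ be $j$-regular. Since $\e_j\leq\beta\leq\lambda$, we have
$\iota(x^t)\in\Z^k$ by \eqref{plateau}. Also $x_0^t$ lies in a unique interval
$I_{\ell(t)}$, which contains the nearest points of $\Sigma_j$.

We first show that the phases $\ell(t)$ advance correctly. Write
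$x^t=\lambda(o_{\ell(t)}+v^t)$ and $q^t=o_{\ell(t)+1}-o_{\ell(t+1)}$. Then
$|v_0^t|\leq2$, and \eqref{conj} and Lemma \ref{smooth} give
$$|v^{t+1}-Pv^t-q^t|\leq3 .$$
Follow the $0$-th coordinate through $n$ applications of $P$. If $s,s+n\in J$,
we get
$$\Big|\sum_{r=0}^{n-1}q_{n-1-r}^{s+r}\Big|\leq3n+4 .$$
Only the components $0$, $1$ and $n-1$ of $q^t$ can be non-zero, and the
components $0$ and $n-1$ are bounded by $8T$. Hence
$|q_1^{s+n-2}|\leq16T+3n+4<30T$. But this number is a multiple of $30T$, so it
vanishes. We conclude that
$$\ell(t+1)\equiv\ell(t)+1\pmod T\qquad\text{whenever }t\pm n\in J .$$
Put $y^t=\Theta_{\ell(t)}^{-1}(x^t)$. For the same $t$, \eqref{conj} gives
\begin{equation}\label{errors}
|y^{t+1}-\sigma_{\ell(t)}(y^t)|\leq\frac{3^nD_j}\lambda\,|x^{t+1}-f_j(x^t)|\leq\zeta .
\end{equation}

Every return time has phase $0$. Conversely, let $t$ be interior and of phase
$0$. As $T\geq2n$, the times $t-n+i$, $0\leq i<n$, have phases $T-n+i$. By
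\eqref{test2}, $y_i^{t-n+i}$ is within $\mu+\zeta$ of $Y_i$. These steps are
idle, so $y_i^t$ is within $\mu+(n+1)\zeta\leq2\mu$ of $Y_i$. By
\eqref{product}, $t$ is a return time. Thus the return times are the interior
elements of one residue class.

Let $t$ be a return time. By \eqref{test1}, the number
$y_0^t=z(e^t)_0+\xi_0^t$ is within $\Lambda\rho_j(x^t)\leq\zeta$ of a point of
$m+\Sigma_{j+1}$, for some $m\in\Z$. Since $|\xi^t|\leq2\mu$ and
$\Sigma_{j+1}\subset[-\mu,\mu]$, necessarily $m=z(e^t)_0$. This proves
\eqref{c1}.

Suppose finally that $t+T$ is a return time too. Apply Lemma \ref{cycle} to
$y^t,\dots,y^{t+T}$, with $\xi'=f_{j+1}(\xi^t)$. By \eqref{errors},
$b\leq T\zeta\leq\mu$ and $2^Tb\leq\beta/4$. The remainder at time $t+\ell_1$
has norm at most $\frac18$. So, by \eqref{test1} as before, its $0$-th
coordinate is within $\zeta$ of $\Sigma_{j+1}$. Part (1) of the lemma then shows
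that $\xi_0'$ is within $\beta/2$ of $\Sigma_{j+1}$. By \eqref{plateau} at level
$j+1$, the hypothesis of part (2) is satisfied. Its conclusion gives
$e^{t+T}=e'$ and $|\xi^{t+T}-\xi'|\leq2^Tb$. In particular
$\iota(\xi^{t+T})=\iota(\xi')$, and \eqref{c3} follows. By \eqref{errors}, the
Cauchy--Schwarz inequality and the choice of $\kappa$,
$$|\xi^{t+T}-\xi'|^2
\leq\frac{T\,4^T9^nD_j^2}{\lambda^2}\sum_{s=t}^{t+T-1}|x^{s+1}-f_j(x^s)|^2
\leq\frac{N_j}2\sum_{s=t}^{t+T-1}|x^{s+1}-f_j(x^s)|^2 .$$
This is \eqref{c2}, and the proof is complete.
\end{proof}

\end{document}
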